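\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\mult}{mult}
\renewcommand{\qed}{{\bf\hspace{\fill}q.e.d.}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Ahlfors}[Lemma]{Ahlfors function}
\newtheorem{Pluecker}[Lemma]{Pl\"ucker inequality}
\newtheorem{Stability}[Lemma]{Stability of transversal kernels}
\begin{document}
\title{The Maximal Multiplicity of Steklov Eigenvalues of Simply
Connected Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{titlepage}
\maketitle
\tableofcontents
\end{titlepage}
\newpage

\section{Introduction}\label{section introduction}
Cheng \cite{Ch} discovered that the multiplicity of the $k$--th Laplace
eigenvalue of a closed surface is bounded in terms of $k$ and the
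genus. Besson \cite{Be} and Nadirashvili \cite{Na} refined his study of
nodal lines and obtained bounds which are linear in $k$. The same
method applies to the Steklov eigenvalues
$0=\sigma_0<\sigma_1\leq\sigma_2\leq\ldots$ of a compact surface with
boundary. These are the numbers $\sigma$ for which some harmonic
function $u\neq0$ obeys $\partial_\nu u=\sigma u$ on the boundary.
Alessandrini and Magnanini \cite{AM} treated simply connected domains,
and Karpukhin, Kokarev and Polterovich \cite{KKP} and Jammes
\cite{Ja1,Ja2} treated all surfaces. Their bounds are again linear in
$k$. On a simply connected surface the best of them are of the form
$k+O(1)$, and the maximal multiplicity is known to be $2$ for $k=1,2$.
On the other hand, for each fixed smooth simply connected domain only
finitely many eigenvalues have multiplicity larger than $2$
\cite{GPPS}. This left open how fast the maximal multiplicity grows
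with $k$, and even whether it is bounded on simply connected planar
domains (compare the survey \cite{GP2}).

We solve this problem for all $k$. The maximal multiplicity of
$\sigma_k$ on smooth bounded simply connected planar domains is
$$M(k)=\left\lfloor\frac{1+\sqrt{8k+1}}{2}\right\rfloor,$$
which is the sequence $1,2,2,3,3,3,4,4,4,4,\ldots$ for
$k=0,1,2,\ldots$. On every other compact orientable surface with
boundary, the maximal multiplicity over all metrics also has the exact
order $\sqrt{k}$. To our knowledge no sublinear bound valid for all
metrics was known on any of these surfaces.

A bound of this order is suggested by the theory of Dirac operators
with potentials.
Schmidt \cite{Sch} uses that the division of a spinor by a power of a
holomorphic function changes the potential only by a factor of modulus
one. On this basis he extends the Pl\"ucker formula of Ferus, Leschke,
Pedit and Pinkall \cite{FLPP} to square integrable potentials. That
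formula adds up contributions from all orders of vanishing which occur
in the kernel, and is therefore quadratic in its dimension. We carry
out a similar division and a similar summation for eigenfunctions. The part
of the Willmore functional is taken by the number of smaller
eigenvalues.

In Section~\ref{section twisting} we multiply Steklov eigenfunctions by
all powers of a function which has modulus one on the boundary, and
find that the products solve one linear pencil of equations. In
Section~\ref{section pluecker} we deduce the upper bound.
Section~\ref{section closed} is a digression on closed surfaces of
genus $g$. There the same division bounds the multiplicities of the
Dirac operator, and lowers the bound for the Laplace--Beltrami operator
from Nadirashvili's $2k+4g-3$ to $2k+2g+2$.
Section~\ref{section transversal} recalls when a multiple eigenvalue
survives a perturbation. In Section~\ref{section points} we construct
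such eigenvalues for a finite matrix of logarithmic interactions, and
in Section~\ref{section densities} we transfer them to surfaces. The
last section realizes them on planar domains and contains the main
theorem.

Several tools are borrowed. Holomorphic maps onto the disc were used
for estimates of Steklov eigenvalues by Hersch, Payne and Schiffer
\cite{HPS} and by Girouard and Polterovich \cite{GP1}. G\'erard and
Kappeler \cite{GK} proved with the shift operator that the related Lax
operator of the Benjamin--Ono equation has simple spectrum. Counting
eigenvectors of a pencil by the sign of an indefinite form goes back to
Pontryagin \cite{Po}. The transversality condition is due to Arnold
\cite{Ar} and Colin de Verdi\`ere \cite{CdV}. The approximation of
boundary densities by oscillating planar domains follows Bucur and
Nahon \cite{BN}.

Throughout, $\Sigma$ is a compact connected oriented surface of genus
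$g$ with $b\geq1$ boundary components, and $\chi=2-2g-b$. Metrics are
smooth up to the boundary, and a metric makes $\Sigma$ a bordered
Riemann surface. Eigenvalues are repeated according to their
multiplicity. The Steklov eigenvalues depend only on the conformal
structure and on the length element $ds$ of the boundary, since they
are the min--max values of
$\int_\Sigma|\nabla u|^2/\int_{\partial\Sigma}|u|^2ds$. We identify a
function on $\partial\Sigma$ with its harmonic extension. For a
symmetric operator or a quadratic form $A$, we denote by $\ind A$ the
maximal dimension of a subspace on which $A$ is negative definite.

\begin{Ahlfors}\label{ahlfors}\cite{Ah,Ga}
On every compact bordered Riemann surface $\Sigma$ there is a
non--constant holomorphic function $\phi$ with $|\phi|=1$ on
$\partial\Sigma$ which has $d\leq g+b$ zeroes, counted with
multiplicity. It is smooth up to the boundary and restricts to an
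orientation preserving covering of the unit circle.\qed
\end{Ahlfors}

If $\Sigma$ is simply connected, then $\phi$ is a Riemann map and
$d=\chi=1$.

\section{Twisted eigenfunctions}\label{section twisting}
We fix a metric on $\Sigma$ and a function $\phi$ as in \ref{ahlfors}.
The form $d\vartheta=d\phi/(i\phi)$ is a positive density on
$\partial\Sigma$, and we work in the complex Hilbert space
$L^2(\partial\Sigma,d\vartheta)$. Let $D=-i\,d/d\vartheta$, and let
$\Lambda$ be the Dirichlet--to--Neumann operator, normalized by
$\ast du=(\Lambda u)\,d\vartheta$ on $\partial\Sigma$. It is
self--adjoint on $H^1(\partial\Sigma)$, non--negative, and has compact
resolvent. Let $\mathcal{O}$ be the space of holomorphic functions on
$\Sigma$ which are smooth up to the boundary. The Cauchy--Riemann
equations give
\begin{equation}\label{cauchy riemann}
\Lambda F=DF,\qquad\Lambda\bar{F}=-D\bar{F}
\qquad\text{for all }F\in\mathcal{O}.
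\end{equation}
Let $\sigma$ be a Steklov eigenvalue of multiplicity $m$, and let $k$
be the number of eigenvalues smaller than $\sigma$. We put
$$Q=\Lambda-\sigma\frac{ds}{d\vartheta}.$$
The kernel of $Q$ consists of smooth functions and has complex
dimension $m$. By the min--max principle $\ind Q=k$.

Let $J$ be the self--adjoint involution which is $1$ on the closure of
$\mathcal{O}$ and $-1$ on its orthogonal complement. For
$F,G\in\mathcal{O}$ Stokes' theorem shows
$$\int_{\partial\Sigma}F\,\phi G\,d\vartheta=
-i\int_{\partial\Sigma}FG\,d\phi=0.$$
Hence $J=-1$ on $\overline{\phi\mathcal{O}}$, where the bar denotes
complex conjugation. For $j\geq1$ we define
$$\mathcal{S}_j=\mathcal{O}+\overline{\phi^j\mathcal{O}},\qquad
\mathcal{S}_{1-j}=\phi^{j-1}\mathcal{O}+\overline{\phi\mathcal{O}},
\qquad c_j=c_{1-j}=jd-\chi.$$

\begin{Lemma}\label{twist}
For every $j\in\mathbb{Z}$ the space $\mathcal{S}_j$ has codimension at
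most $c_j$ in $C^\infty(\partial\Sigma,\mathbb{C})$, and
$$Q(\phi^jv)=\phi^j(Q+jJ)v\qquad\text{for all }v\in\mathcal{S}_j.$$
\end{Lemma}

\begin{proof}
We have $\mathcal{S}_j=\phi^p\mathcal{O}+\overline{\phi^q\mathcal{O}}$
with integers $p\geq0$ and $q\geq1$ which obey
$$p+j\geq0,\qquad q-j\geq0,\qquad c_j=(p+q)d-\chi.$$
A smooth harmonic function $v$ is of the form $F+\bar{G}$ with
$F,G\in\mathcal{O}$ if the holomorphic form $\partial v$ has no
periods. These are $1-\chi$ linear conditions. Divisibility of $F$ by
$\phi^p$ and of $G$ by $\phi^q$ amounts to $(p+q)d$ linear conditions
on the pair $(F,\bar{G})$. The function $v$ determines this pair up to
multiples of $(1,-1)$, and $(1,-1)$ does not satisfy the conditions
because $q\geq1$. So they impose at most $(p+q)d-1$ conditions on $v$.
This proves the first claim.

Let $v=v_++v_-$ with $v_+\in\phi^p\mathcal{O}$ and
$v_-\in\overline{\phi^q\mathcal{O}}$, so that $Jv=v_+-v_-$. On the
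boundary $\phi^{-1}=\bar{\phi}$. Therefore $\phi^jv_+$ is the boundary
value of a holomorphic function, and $\phi^jv_-$ is that of an
anti--holomorphic one. By (\ref{cauchy riemann}) we get $\Lambda v=DJv$
and
$$\Lambda(\phi^jv)=D(\phi^jJv)=\phi^j(D+j)Jv=\phi^j(\Lambda+jJ)v.$$
The function $ds/d\vartheta$ commutes with $\phi^j$, and the second
claim follows.
\end{proof}

Thus the operator $Q+jJ$ agrees on $\mathcal{S}_j$ with a unitary
conjugate of $Q$. In particular its kernel contains
$\mathcal{S}_j\cap\phi^{-j}\ker Q$. Moreover, by density its index is
attained on a space of smooth functions. The intersection of this space
with $\mathcal{S}_j$ has codimension at most $c_j$ in it, and $\phi^j$
maps the intersection to a space on which $Q$ is negative definite. We
have shown

\begin{Corollary}\label{kernel and index}
For all $j\in\mathbb{Z}$,
$$\dim\ker(Q+jJ)\geq m-c_j\qquad\text{and}\qquad
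\ind(Q+jJ)\leq k+c_j.$$\qed
\end{Corollary}

\section{A Pl\"ucker inequality}\label{section pluecker}
Each single kernel in Corollary~\ref{kernel and index} is of the size
of $m$. Since the family $Q+jJ$ is linear in $j$, these kernels are
mutually orthogonal with respect to $J$, and their dimensions can be
added. We need a standard form of the min--max principle.

\begin{Lemma}\label{min max}
Let $A$ be self--adjoint and bounded below, with compact resolvent. Let
$L$ be a subspace of its domain with $\langle Av,v\rangle\leq0$ for all
$v\in L$ and $L\cap\ker A=0$. Then $\dim L\leq\ind A$.
\end{Lemma}

\begin{proof}
Otherwise some $v\neq0$ in $L$ is orthogonal to all eigenvectors with
negative eigenvalues. On their orthogonal complement $A$ is
non--negative. Hence $\langle Av,v\rangle\leq0$ forces $Av=0$, which is
excluded.
\end{proof}

\begin{Pluecker}\label{pluecker}
Let $\sigma$ be a Steklov eigenvalue of $\Sigma$ of multiplicity $m$,
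and let $k$ be the number of smaller eigenvalues. If $\Sigma$ has an
Ahlfors function with $d$ zeroes, then for all integers $T\geq1$
$$\sum_{j=1}^{T}(m+\chi-jd)\leq k+m.$$
In particular, $k\geq m(m-1)/2$ if $\Sigma$ is simply connected.
\end{Pluecker}

\begin{proof}
For $T=1$ the claim follows from $\chi\leq1\leq d$. Let $T\geq2$, and
put $V_j=\ker(Q+jJ)$. This is the eigenspace of $JQ$ for the eigenvalue
$-j$, so the sum of all $V_j$ is direct. For $v\in V_j$ and
$w\in V_{j'}$ we have
$$-j\langle Jv,w\rangle=\langle Qv,w\rangle=\langle v,Qw\rangle=
-j'\langle Jv,w\rangle.$$
Hence $\langle Jv,w\rangle=0$ if $j\neq j'$. For a finite sum
$v=\sum v_j$ with $v_j\in V_j$ and for real $t$ it follows that
\begin{equation}\label{diagonal}
\langle(Q+tJ)v,v\rangle=\sum_j(t-j)\langle Jv_j,v_j\rangle.
\end{equation}
We split $V_j=V_j^+\oplus V_j^-$ so that the form
$\langle J\cdot,\cdot\rangle$ is non--negative on $V_j^+$ and
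non--positive on $V_j^-$. Let
$$L^\pm=\bigoplus_{j=2-T}^{T-1}V_j^\pm.$$
By (\ref{diagonal}) the operator $Q+TJ$ is non--positive on $L^-$, and
its kernel $V_T$ meets $L^-$ only in $0$. In the same way $Q+(1-T)J$ is
non--positive on $L^+$, and its kernel $V_{1-T}$ meets $L^+$ only in
$0$. Lemma~\ref{min max} and Corollary~\ref{kernel and index} give
$\dim L^\pm\leq k+c_T$. Consequently
$$2\sum_{j=1}^{T-1}(m-c_j)\leq\dim L^++\dim L^-\leq2(k+c_T).$$
We divide by $2$ and add $m-c_T$ to both sides. This gives the
inequality. For $d=\chi=1$ and $T=m$ its left hand side equals
$m(m+1)/2$.
\end{proof}

With $t=T-1\geq1$ the inequality can be written as
$$m\leq\frac{k+d-\chi}{t}+\frac{d(t+3)}{2}-\chi.$$
For $k\geq1$ we choose $t=\lceil\sqrt{2(k+d-\chi)/d}\,\rceil$. The
number of eigenvalues smaller than $\sigma_k$ is at most $k$, and it is
positive for $k\geq1$. This yields

\begin{Corollary}\label{upper bound}
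For all metrics on $\Sigma$ and all $k\geq1$,
$$\mult\sigma_k\leq\sqrt{2d(k+d-\chi)}+2d-\chi
\qquad\text{with }d=g+b.$$
If $\Sigma$ is simply connected, then $\mult\sigma_k\leq M(k)$.\qed
\end{Corollary}

\section{Closed surfaces}\label{section closed}
On a closed surface no non--constant holomorphic function has modulus
one where the eigenvalue equation is posed. So the linear pencil is
lost, but a single division still gives a bound. The results of this
section are not used later.

Let $X$ be a closed Riemann surface of genus $g$ with a conformal
metric, and let $L$ be a Hermitian holomorphic line bundle on $X$. The
operator $\bar{\partial}^\ast\bar{\partial}$ acts on sections of $L$,
and $\bar{\partial}\bar{\partial}^\ast$ acts on $L$--valued
$(0,1)$--forms. Both have the same positive eigenvalues, and their
kernels have the dimensions $h^0(L)$ and $h^1(L)$.

\begin{Theorem}\label{dolbeault}
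Let $\lambda>0$ be an eigenvalue of $\bar{\partial}^\ast\bar{\partial}$
of complex multiplicity $m$, and let $n$ be the number of eigenvalues
in $(0,\lambda)$. If $X$ carries a meromorphic function $\phi$ of
degree $d\geq1$, then
$$m\leq2n+h^0(L)+h^1(L)+2d.$$
\end{Theorem}

\begin{proof}
After composing $\phi$ with a M\"obius transformation we may assume
that its poles are simple. To an eigensection $\psi$ we associate
$\eta=\lambda^{-1/2}\bar{\partial}\psi$, so that
$\bar{\partial}^\ast\eta=\lambda^{1/2}\psi$. Suppose that $\psi$ and
$\eta$ both vanish at the poles of $\phi$. These are $2d$ linear
conditions on $\psi$. In a coordinate $z$ centred at a pole, the two
equations then show $\psi=\alpha z+O(|z|^2)$ and
$\eta=\beta\bar{z}+O(|z|^2)$. Hence $\phi\psi$ and $\bar{\phi}\eta$
extend to Lipschitz sections, and
$$\bar{\partial}(\phi\psi)=\lambda^{1/2}\phi\eta,\qquad
\bar{\partial}^\ast(\bar{\phi}\eta)=\lambda^{1/2}\bar{\phi}\psi.$$
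Since $|\phi|=|\bar{\phi}|$, it follows that
\begin{equation}\label{sum zero}
\left(\|\bar{\partial}(\phi\psi)\|^2-\lambda\|\phi\psi\|^2\right)+
\left(\|\bar{\partial}^\ast(\bar{\phi}\eta)\|^2-
\lambda\|\bar{\phi}\eta\|^2\right)=0.
\end{equation}
We require in addition that $\phi\psi$ and $\bar{\phi}\eta$ be
orthogonal to all eigenspaces of $\bar{\partial}^\ast\bar{\partial}$
and $\bar{\partial}\bar{\partial}^\ast$, respectively, with eigenvalues
smaller than $\lambda$. These are $2n+h^0(L)+h^1(L)$ further linear
conditions. If the claim fails, some $\psi\neq0$ satisfies all
conditions. Then both brackets in (\ref{sum zero}) are non--negative,
so both vanish, and $\phi\psi$ is an eigensection for $\lambda$. This
means $\bar{\partial}^\ast(\phi\eta)=\phi\,\bar{\partial}^\ast\eta$.
The difference of the two sides is a contraction of $\eta$ with
$\partial\phi$, and $\partial\phi$ has only finitely many zeroes.
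Therefore $\eta=0$ and $\psi=0$, a contradiction.
\end{proof}

Every $X$ carries a meromorphic function of degree
$1\leq d\leq\lfloor(g+3)/2\rfloor$ \cite[Chapter~V]{ACGH}. For the
trivial bundle we have $h^0=1$ and $h^1=g$, and
$2\bar{\partial}^\ast\bar{\partial}$ is the Laplace--Beltrami operator.

\begin{Corollary}\label{laplace}
The Laplace--Beltrami eigenvalues $0=\lambda_0<\lambda_1\leq\ldots$ of
any metric on a closed orientable surface of genus $g$ obey, for
$k\geq1$,
$$\mult\lambda_k\leq2k-1+g+2d\leq2k+2g+2.$$
Here $d$ is the least degree of a non--constant meromorphic function.
\qed
\end{Corollary}

For $g\geq3$ this is smaller than the bound $2k+4g-3$ of \cite{Na}. A
bound with the slope $2$ in $g$ was known for $k=1$, namely
S\'evennec's $2g+3$ \cite{Se}. For even $g$ the corollary gives
$2k+2g+1$, which extends his bound to all $k$. In hyperelliptic
conformal classes it gives $2k+g+3$. Unlike ours, the bounds in
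\cite{Na,Se} also cover Schr\"odinger operators.

Now let $L$ be a square root of the canonical bundle. Then
$\sqrt{2}(\bar{\partial}+\bar{\partial}^\ast)$ is the Dirac operator of
the corresponding spin structure, and
$h=h^0(L)=h^1(L)\leq(g+1)/2$ \cite{Hi}. Its eigenspaces are
quaternionic vector spaces. We list its positive eigenvalues
$\mu_1\leq\mu_2\leq\ldots$ with quaternionic multiplicities. The
eigenspace of $\mu_k$ has the same complex dimension as the eigenspace
of $\bar{\partial}^\ast\bar{\partial}$ for $\mu_k^2/2$, and
$n\leq2(k-1)$.

\begin{Corollary}\label{dirac}
For every metric and every spin structure on a closed orientable
surface of genus $g$,
$$\mult_{\mathbb{H}}\mu_k\leq2k-2+h+d\leq2k+g.$$
On the sphere $\mu_1$ is simple, and its eigenspinors have no zeroes.
\end{Corollary}

\begin{proof}
Only the last claim remains. Suppose that $(\psi,\eta)$ vanishes at a
point, and let $\phi$ have a simple pole there and no other pole. Since
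$n=h=0$, no orthogonality conditions are needed in the preceding proof,
which gives $\psi=0$.
\end{proof}

For $k=1$ and $g\leq1$ the bound $h+d$ is optimal. On tori it equals
$3$ for the trivial spin structure and $2$ for the others. These values
are attained on the hexagonal and the square flat torus, respectively.
We are not aware of an earlier bound for these multiplicities which is
independent of the metric. For the Dirac operator of planar domains
with infinite mass boundary conditions, simplicity of the first
positive eigenvalue is obtained in \cite{AQ} by a continuity method.

\section{Transversal kernels}\label{section transversal}
Let $A_s$ be a $C^1$ family of bounded symmetric operators on a real
Hilbert space, with $s$ in an open subset of $\mathbb{R}^N$. We do not
distinguish these operators from their quadratic forms. We call the
family \emph{transversal} at $s^0$ if $A_{s^0}$ is a Fredholm operator
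and the restrictions of the forms $\partial A_s/\partial s_a$ at $s^0$
to $K=\ker A_{s^0}$ span the space of all quadratic forms on $K$.

This property is preserved by the substitution
$A_s\mapsto R_s^tA_sR_s$ with a $C^1$ family of invertible operators
$R_s$, because the terms containing the derivative of $R_s$ vanish on
the kernel. It is also unaffected by invertible direct summands. Hence
both transversality and the dimension of the kernel are preserved when
we pass to the Schur complement of an invertible block.

\begin{Stability}\label{stability}
Let $A_s$ be transversal at $s^0$ with $\dim K=m$ and
$\ind A_{s^0}<\infty$, and let $U$ be a closed ball around $s^0$ in its
domain. Every continuous symmetric family $A'_s$ on $U$ which is
sufficiently close to $A_s$, uniformly in norm, has a member with an
$m$--dimensional kernel and with index $\ind A_{s^0}$. If $A'_s$ is
sufficiently close to $A_s$ in $C^1$, this member can be chosen so that
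the family $A'_s$ is transversal there.
\end{Stability}

\begin{proof}
We write all operators as block matrices with respect to
$K\oplus K^\perp$. After shrinking $U$, the $K^\perp$--blocks of $A_s$
and of $A'_s$ are invertible and have index $\ind A_{s^0}$. Let $S(s)$
and $S'(s)$ be their Schur complements, which are quadratic forms on
$K$. At a zero of $S'$ the operator $A'_s$ has the required kernel and
index.

We have $S(s^0)=0$, and $\mathcal{L}=dS(s^0)$ is surjective by
transversality. We restrict $s$ to an affine subspace through $s^0$ on
whose direction $\mathcal{L}$ is bijective. Then we shrink $U$ until
$\|1-\mathcal{L}^{-1}dS\|\leq1/2$ on $U$. If $S'$ is uniformly close to
$S$, the map $s\mapsto s-\mathcal{L}^{-1}S'(s)$ sends $U$ to itself,
and Brouwer's theorem provides a zero of $S'$. If $S'$ is also
$C^1$--close to $S$, then $dS'$ is bijective on $U$.
\end{proof}

\section{Point interactions}\label{section points}
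For distinct real numbers $x_1,\ldots,x_N$ and $s\in\mathbb{R}^N$ we
consider the quadratic form
$$B_s(c)=\sum_{a\neq a'}c_ac_{a'}\log\frac{1}{|x_a-x_{a'}|}
+\sum_as_ac_a^2$$
on the hyperplane $H=\{c\in\mathbb{R}^N\mid\sum c_a=0\}$. It describes
$N$ small pieces of the boundary which carry all of its length. We
shall produce a transversal kernel of dimension $m$ with only
$N=m(m+1)/2$ points, by adding one cluster of points at a time.

We first describe the shape of a cluster. For real numbers
$\xi_0<\ldots<\xi_m$ let $e_0,\ldots,e_m\in\mathbb{R}^{m+1}$ be the
coefficient vectors of the divided differences:
$$e_p(i)=\prod_{i'\leq p,\ i'\neq i}(\xi_i-\xi_{i'})^{-1}
\quad\text{for }i\leq p,\qquad e_p(i)=0\quad\text{for }i>p.$$
They form a basis, and no entry of $e_m$ vanishes. The sum of the
entries of $e_p$ is $1$ for $p=0$ and $0$ otherwise. For
$r\in\mathbb{R}^{m+1}$ let $C_r$ be the symmetric matrix with diagonal
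$r$ and with off--diagonal entries $L_{ii'}=-\log|\xi_i-\xi_{i'}|$.
There is exactly one $r^0$ with $C_{r^0}e_m=0$.

\begin{Lemma}\label{cluster}
For $m\geq2$ the numbers $\xi_i$ can be chosen so that $C_{r^0}$ is
non--degenerate on the span of $e_1,\ldots,e_{m-1}$.
\end{Lemma}

\begin{proof}
For the moment we regard the $L_{ii'}$ with $i<i'$ as independent
variables, and define $r^0$ by the same equation. The determinant of
$(\langle C_{r^0}e_p,e_{p'}\rangle)_{1\leq p,p'<m}$ is a polynomial
$\Delta(\xi,L)$ in $L$. Its coefficients are rational functions of
$\xi$, without poles at tuples of distinct complex numbers. For a
vector with the entries $e_m(i)f_i$, the quadratic form $C_{r^0}$ takes
the value
$$-\sum_{i<i'}L_{ii'}\,e_m(i)e_m(i')\,(f_i-f_{i'})^2.$$
For real $\xi$ and $L_{ii'}=-e_m(i)e_m(i')$ this form is non--negative
and vanishes only on $\mathbb{R}e_m$. So the polynomial
$\Delta(\xi,\cdot)$ is not zero.

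Suppose now that $\Delta$ vanishes for $L_{ii'}=-\log(\xi_{i'}-\xi_i)$
and all $\xi_0<\ldots<\xi_m$. We continue this identity analytically
along loops in the space of tuples of distinct complex numbers. The
standard generators of the pure braid group change one of the
logarithms by $\pm2\pi\sqrt{-1}$ and fix the others. Hence
$\Delta(\xi,\cdot)$ vanishes on a translate of the lattice
$(2\pi\sqrt{-1}\,\mathbb{Z})^{m(m+1)/2}$. Then it is the zero
polynomial, a contradiction.
\end{proof}

\begin{Proposition}\label{finite model}
For every $m\geq2$ there are $N=m(m+1)/2$ distinct real numbers $x_a$
and $s^0\in\mathbb{R}^N$ such that the kernel of $B_{s^0}$ on $H$ has
dimension $m$ and the family $B_s$ is transversal at $s^0$.
\end{Proposition}

\begin{proof}
For $m=2$ any three points will do, since $c_1^2,c_2^2,c_3^2$ form a
basis of the quadratic forms on the plane $H$. We pass from $m$ to
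$m+1$ in four steps.

\noindent{\bf 1. The position of the new cluster.}
It is convenient to remove the constraint $c\in H$ by a multiplier. Let
$A_s$ be the symmetric matrix of the form
$$(\gamma,c)\mapsto2\gamma\sum_ac_a+B_s(c)
\qquad\text{on }\mathbb{R}\oplus\mathbb{R}^N.$$
The projection $(\gamma,c)\mapsto c$ identifies its kernel with the
kernel of $B_s$ on $H$, and one family is transversal if and only if
the other is. Let $K=\ker A_{s^0}$ and
$$w(x)=\left(1,-\log|x-x_1|,\ldots,-\log|x-x_N|\right).$$
The components of $w$ are linearly independent real analytic functions
on the interval $x>\max x_a$. So the functions $\langle w(x),v\rangle$,
with $v$ in a basis of $K$, have a Wronskian which does not vanish at
some point $y$ of this interval. We put $w_p=w^{(p)}(y)/p!$. Then
$w_0,\ldots,w_{m-1}$ restrict to a basis of the dual space of $K$.

We choose $\xi$ by Lemma~\ref{cluster}. For small $\varepsilon>0$ and
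$\ell=\log(1/\varepsilon)$ we add the $m+1$ points
$y+\varepsilon\xi_i$, with the diagonal entries $\ell+r_i$. The total
number of points is $(m+1)(m+2)/2$. The enlarged matrix has the
diagonal blocks $A_s$ and
$\widehat{C}=C_r+\ell\,\mathbf{1}\mathbf{1}^t$, where
$\mathbf{1}=(1,\ldots,1)$. Its off--diagonal block maps $e_p$ to
\begin{equation}\label{differences}
\sum_ie_p(i)\,w(y+\varepsilon\xi_i)=
\varepsilon^p\left(w_p+O(\varepsilon)\right).
\end{equation}

\noindent{\bf 2. New parameters.}
Let $(\omega,\zeta)\in\mathbb{R}^m\times\mathbb{R}$ range over a
bounded set, and put
$$e=e_m-\sum_{p=0}^{m-1}\varepsilon^{m-p}\omega_pe_p.$$
For small $\varepsilon$ no entry of $e$ vanishes. Hence there is a
unique $r=r(\varepsilon,\omega,\zeta)$ for which the first $m$ entries
of $\widehat{C}e$ are zero and the last entry is
$\varepsilon^{2m}\zeta/e_m(m)$. Indeed, the $i$--th of these equations
is solved for $r_i$ by a division by $e(i)$. With this choice
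$$\langle\widehat{C}e,e_p\rangle=0\quad\text{for }p<m,\qquad
\langle\widehat{C}e,e\rangle=\varepsilon^{2m}\zeta.$$
As $\varepsilon\to0$ we have $e\to e_m$ and
$\ell\langle\mathbf{1},e\rangle=-\ell\varepsilon^m\omega_0\to0$.
Therefore $r$ converges to $r^0$, in the $C^1$--norm with respect to
$(\omega,\zeta)$.

\noindent{\bf 3. The limit of the Schur complement.}
In the basis $e_0,\ldots,e_{m-1},\varepsilon^{-m}e$ of
$\mathbb{R}^{m+1}$ the enlarged matrix takes the form
$$\begin{pmatrix}
A_s & G & h_\varepsilon\\
G^t & C' & 0\\
h_\varepsilon^t & 0 & \zeta
\end{pmatrix}.$$
The columns of $G$ are the vectors (\ref{differences}) with $p<m$. By
the same formula, $h_\varepsilon$ converges in $C^1$ to
$$h(\omega)=w_m-\sum_{p=0}^{m-1}\omega_pw_p.$$
The matrix $C'$ has the entries $\langle C_re_p,e_{p'}\rangle$, except
that $\ell$ is added to the entry with $p=p'=0$. By Lemma~\ref{cluster}
it is invertible for small $\varepsilon$. Its inverse is bounded, the
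first row and column of the inverse are $O(1/\ell)$, and the same holds
for the derivatives with respect to $(\omega,\zeta)$. The first column
of $G$ is bounded and the others are $O(\varepsilon)$. So
$GC'^{-1}G^t$ tends to zero in $C^1$. Hence the Schur complement of
$C'$ converges in $C^1$ to the family
\begin{equation}\label{limit family}
\begin{pmatrix}
A_s & h(\omega)\\
h(\omega)^t & \zeta
\end{pmatrix}.
\end{equation}

\noindent{\bf 4. Transversality.}
By step~1 there is an $\omega^0$ with $h(\omega^0)\perp K$. We write
$h(\omega^0)=A_{s^0}v_0$ and put
$\zeta^0=\langle h(\omega^0),v_0\rangle$. At $(s^0,\omega^0,\zeta^0)$
the kernel of (\ref{limit family}) is the sum of $K\oplus0$ and the
line through $(-v_0,1)$. We write the forms on this kernel as block
matrices. By the induction hypothesis, variations of $s$ produce every
$K$--block. Variations of $\omega$ do not change this block, and by
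step~1 they produce every off--diagonal block. Variations of $\zeta$
change only the last diagonal entry. So (\ref{limit family}) is
transversal at this point.

By \ref{stability}, for small $\varepsilon$ the enlarged matrix has an
$(m+1)$--dimensional kernel for some $(s,\omega,\zeta)$, and it is
transversal there with respect to these parameters. They enter the
matrix only through its diagonal entries $s$ and $\ell+r$. By the chain
rule it is therefore transversal with respect to the diagonal entries.
\end{proof}

\section{Concentration of the boundary length}\label{section densities}
We fix a conformal structure on $\Sigma$. For a bounded density
$\rho\geq0$ on $\partial\Sigma$ which is not zero we consider the form
$$Q_\rho(u)=\int_\Sigma|\nabla u|^2-\pi\int_{\partial\Sigma}u^2\rho
\qquad\text{on }H^{1/2}(\partial\Sigma,\mathbb{R}).$$
It is a compact perturbation of the scalar product. Its kernel is the
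eigenspace of the problem $\ast du=\sigma\rho u$ for $\sigma=\pi$, and
its index is the number of eigenvalues smaller than $\pi$.

We pass to the inverse operator. For a density $\mu$ of total mass zero
let $u_\mu$ be a harmonic function with $\ast du_\mu=\pi\mu$ on
$\partial\Sigma$, and let $I(\mu)=\int u_\mu\mu$. We restrict $I$ to
the Hilbert space of the densities $\mu=u\rho$ of mass zero with finite
norm $\int\mu^2/\rho$. There it defines a compact operator, which maps
$\mu$ to $\rho u_\mu$ if the constant in $u_\mu$ is fixed by
$\int u_\mu\rho=0$. The eigenvalues of this operator are the numbers
$\pi/\sigma$ for the positive eigenvalues $\sigma$. Put
$$P_\rho(\mu)=\int\frac{\mu^2}{\rho}-I(\mu).$$
Then $u\mapsto u\rho$ is an isomorphism from $\ker Q_\rho$ onto
$\ker P_\rho$, and
\begin{equation}\label{index shift}
\ind Q_\rho=1+\ind P_\rho.
\end{equation}
The summand $1$ comes from the eigenvalue $\sigma=0$.

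\begin{Proposition}\label{step densities}
For every $m\geq2$ there is an integer $\kappa\leq m(m-1)/2$ with the
following property. On the boundary of every compact bordered Riemann
surface there is a smooth family of bounded densities $\rho_s\geq0$,
and a parameter $s^1$, such that $Q_{\rho_s}$ is transversal at $s^1$
and has there an $m$--dimensional kernel and the index $\kappa$.
\end{Proposition}

\begin{proof}
We take $x_a$ and $s^0$ from Proposition~\ref{finite model} and put
$\kappa=1+\ind(-B_{s^0})$. Since $\dim H=N-1$, we have
$\kappa\leq N-m=m(m-1)/2$.

Near some boundary point we choose a holomorphic coordinate $x$ which
vanishes at this point and is real on $\partial\Sigma$. The Neumann
function of $\Sigma$ is the symmetrized Green's function of the double
of $\Sigma$. Hence, for $\mu$ of mass zero with support near $x=0$,
$$I(\mu)=\iint\left(\log\frac{1}{|x-x'|}+R(x,x')\right)\mu(x)\mu(x')$$
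with a smooth function $R$. Adding a constant to the integral kernel
does not change $I(\mu)$.

Let $\varepsilon>0$ be small and $\ell=\log(1/\varepsilon)$. Let
$\beta_a$ be the uniform probability density on the interval of length
$\varepsilon^2$ with centre $\varepsilon x_a$. For $s$ near $s^0$ we
define
$$\rho_s=\sum_a\alpha_a\beta_a\qquad\text{with}\qquad
\alpha_a^{-1}=\ell+\tfrac{3}{2}-s_a.$$
The densities in the domain of $P_{\rho_s}$ are
$\mu=\sum(c_a+f_a)\beta_a$, where $c\in H$ and $f_a\in L^2(\beta_a)$
has mean zero. By rescaling we regard $f_a$ as a function of
$\tau\in[0,1]$. The Hilbert space of the pairs $(c,f)$ then depends
neither on $\varepsilon$ nor on $s$.

We subtract $\ell+R(0,0)$ from the integral kernel of $I$. Between two
different intervals it then equals
$-\log|x_a-x_{a'}|+O(\varepsilon)$. On a single interval it equals
$\ell-\log|\tau-\tau'|+O(\varepsilon)$. The kernel $-\log|\tau-\tau'|$
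defines a bounded form on $L^2([0,1])$ and has the integral $3/2$.
Since
$\int\mu^2/\rho_s=\sum\alpha_a^{-1}(c_a^2+\|f_a\|^2)$, we obtain
$$P_{\rho_s}(\mu)=-B_s(c)+\sum_a\left(\ell+\tfrac{3}{2}-s_a\right)
\|f_a\|^2+E_\varepsilon(c,f).$$
The quadratic form $E_\varepsilon$ does not depend on $s$, and
$$|E_\varepsilon(c,f)|\leq
C\left(\varepsilon|c|^2+|c|\,\|f\|+\|f\|^2\right).$$
After the substitution $f\mapsto f/\sqrt{\ell}$ this family converges
in $C^1$, as $\varepsilon\to0$, to $-B_s(c)+\|f\|^2$. By
\ref{stability} we can fix $\varepsilon$ and find an $s^1$ at which
$P_{\rho_s}$ is transversal, with an $m$--dimensional kernel and with
the index $\kappa-1$. By (\ref{index shift}) the form $Q_{\rho_{s^1}}$
has the required kernel and index. Finally, for $\mu=u\rho_s$ we have
$$\frac{\partial P_{\rho_s}}{\partial s_a}(\mu)=
-\alpha_a^2\int u^2\beta_a,\qquad
\frac{\partial Q_{\rho_s}}{\partial s_a}(u)=
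-\pi\alpha_a^2\int u^2\beta_a.$$
So $Q_{\rho_s}$ is transversal at $s^1$ as well.
\end{proof}

\section{Maximal multiplicities}\label{section maximal}
It remains to replace the step densities by the length elements of
smooth metrics and of planar domains. We use that $Q_{\rho_n}$
converges to $Q_\rho$ in norm whenever the $\rho_n$ are uniformly
bounded and converge weakly to $\rho$. This holds because the embedding
of $H^{1/2}(\partial\Sigma)$ into $L^2(\partial\Sigma)$ is compact.

\begin{Proposition}\label{examples}
Let $m\geq2$. In each of the following classes there is a member which
has a Steklov eigenvalue of multiplicity $m$ with exactly $m(m-1)/2$
smaller eigenvalues:
\begin{description}
\item[(i)] the smooth metrics in a given conformal class on $\Sigma$;
\item[(ii)] the smooth bounded simply connected planar domains.
\end{description}
\end{Proposition}

\begin{proof}
Let $\rho_s$ be the family of Proposition~\ref{step densities}, with
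$s$ in a small closed ball $U$ around $s^1$.

\noindent{\bf 1. Smooth metrics.}
We express the densities in a fixed smooth parameter of the boundary.
We convolve $\rho_s$ with a non--negative smooth kernel of width
$\delta$ and mass one, and add the constant $2\delta$. This gives
smooth densities $\rho_s^\delta\geq2\delta$ which depend continuously
on $s$. As $\delta\to0$, the forms $Q_{\rho_s^\delta}$ converge to
$Q_{\rho_s}$ uniformly on $U$. By \ref{stability} one of them has an
$m$--dimensional kernel and the index $\kappa$. Every smooth positive
density is the boundary length element of a metric in the given
conformal class. For this metric $\pi$ is a Steklov eigenvalue of
multiplicity $m$ with $\kappa$ smaller eigenvalues.

The number $\kappa\leq m(m-1)/2$ does not depend on $\Sigma$. On the
disc the Pl\"ucker inequality~\ref{pluecker} gives the opposite
inequality. Hence $\kappa=m(m-1)/2$, and (i) is proven.

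\noindent{\bf 2. Planar domains.}
Let $\Sigma$ be the unit disc, with the angle $\theta$ as the parameter
of the boundary. We fix $\delta$ so small that $Q_{\rho_s^\delta}$ is
within half of the distance from $Q_{\rho_s}$ which is allowed by
\ref{stability}. Put
$$\Psi(z)=\frac{1+z}{1-z},\qquad
\mathcal{M}(t)=\frac{1}{2\pi}\int_0^{2\pi}|\Psi(te^{i\theta})|\,d\theta
\quad\text{for }0\leq t<1.$$
Parseval's identity for $\sqrt{\Psi}$ shows that $\mathcal{M}$ is a
non--constant power series with non--negative coefficients. Moreover
$\mathcal{M}(0)=1$, and $\mathcal{M}(t)\to\infty$ for $t\to1$. So
$\mathcal{M}$ is a diffeomorphism from $(0,1)$ onto $(1,\infty)$.

Let $a_s$ be the holomorphic function on the disc without zeroes which
obeys $a_s(0)>0$ and $|a_s|=\mathcal{M}^{-1}(\rho_s^\delta/\delta)$ on
the circle. It is smooth on the closed disc, depends continuously on
$s$, and satisfies $|a_s|<1$. We define holomorphic functions $F_{s,n}$
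by
$$F_{s,n}(0)=0,\qquad F_{s,n}'(z)=\delta\,\Psi\left(a_s(z)z^n\right).$$
The real part of $F'_{s,n}$ is positive on the closed disc. Integration
along segments shows that $F_{s,n}$ is injective there. So it maps the
disc onto a smooth bounded simply connected domain. The Steklov problem
of this domain is the one of the disc with the density
$|F'_{s,n}|\,d\theta$.

These densities are bounded uniformly in $s$ and $n$. By averaging over
the fast variable $n\theta$, we see that $|F'_{s_n,n}|$ converges
weakly to $\delta\,\mathcal{M}(|a_s|)=\rho_s^\delta$ whenever
$s_n\to s$ and $n\to\infty$. Hence the corresponding forms converge to
$Q_{\rho_s^\delta}$ uniformly on $U$. For large $n$, another
application of \ref{stability} yields an $s$ for which the domain has
the eigenvalue $\pi$ with multiplicity $m$ and with $\kappa$ smaller
eigenvalues.
\end{proof}

In these examples the multiple eigenvalue equals $\sigma_k$ for
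$m(m-1)/2\leq k<m(m+1)/2$. These are exactly the $k$ with $M(k)=m$.
The eigenvalue $\sigma_0$ is always simple. Together with
Corollary~\ref{upper bound} this proves the main result.

\begin{Theorem}\label{main}\mbox{}
\begin{description}
\item[(i)] For every $k\geq0$ the maximal multiplicity of the Steklov
eigenvalue $\sigma_k$ on smooth bounded simply connected planar domains
is
$$\left\lfloor\frac{1+\sqrt{8k+1}}{2}\right\rfloor.$$
The maximum over all smooth metrics on the disc has the same value.
\item[(ii)] Let $\Sigma$ be a compact connected orientable surface of
genus $g$ with $b\geq1$ boundary components, and let $k\geq1$. In every
conformal class the maximal multiplicity of $\sigma_k$ is at least the
number in (i). It is at most
$$\sqrt{2(g+b)(k+3g+2b-2)}+4g+3b-2.$$
\end{description}\qed
\end{Theorem}

The theorem gives the exact value only for simply connected surfaces.
For the other orientable surfaces it determines the order of growth in
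$k$, but not the leading constant, and non--orientable surfaces are not
covered. For large $g$ or $b$ and small $k$ the bounds in
\cite{KKP,Ja2} remain better. The bounds of
Section~\ref{section closed} are linear in $k$, and we have not shown
that this order is optimal. For the Laplace--Beltrami operator on the
sphere the bound $2k-1$ of \cite{HHN} for $k\geq2$ is smaller than the
one in Corollary~\ref{laplace}, while the round metric only gives
multiplicities of the order $\sqrt{k}$. Our argument does not decide
whether a Pl\"ucker inequality holds in that case.

\begin{thebibliography}{GPPS}
\bibitem[Ah]{Ah} L.~Ahlfors: Open Riemann surfaces and extremal
problems on compact subregions. Comment. Math. Helv. {\bf 24} (1950),
100--134.
\bibitem[AM]{AM} G.~Alessandrini, R.~Magnanini: Elliptic equations in
divergence form, geometric critical points of solutions, and Stekloff
eigenfunctions. SIAM J. Math. Anal. {\bf 25} (1994), 1259--1268.
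\bibitem[AQ]{AQ} H.~Ammari, J.~Qiu: On the Dirac Faber--Krahn
conjecture. arXiv:2610.08665.
\bibitem[ACGH]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths,
J.~Harris: Geometry of algebraic curves, Vol.~I. Springer, 1985.
\bibitem[Ar]{Ar} V.~I.~Arnold: Modes and quasimodes. Funct. Anal. Appl.
{\bf 6} (1972), 94--101.
\bibitem[Be]{Be} G.~Besson: Sur la multiplicit\'e de la premi\`ere
valeur propre des surfaces riemanniennes. Ann. Inst. Fourier {\bf 30}
(1980), 109--128.
\bibitem[BN]{BN} D.~Bucur, M.~Nahon: Stability and instability issues
of the Weinstock inequality. Trans. Amer. Math. Soc. {\bf 374} (2021),
2201--2223.
\bibitem[Ch]{Ch} S.-Y.~Cheng: Eigenfunctions and nodal sets. Comment.
Math. Helv. {\bf 51} (1976), 43--55.
\bibitem[CdV]{CdV} Y.~Colin de Verdi\`ere: Sur une hypoth\`ese de
transversalit\'e d'Arnold. Comment. Math. Helv. {\bf 63} (1988),
184--193.
\bibitem[FLPP]{FLPP} D.~Ferus, K.~Leschke, F.~Pedit, U.~Pinkall:
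Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue
estimates and energy estimates of harmonic 2--tori. Invent. Math.
{\bf 146} (2001), 507--593.
\bibitem[Ga]{Ga} A.~Gabard: Sur la repr\'esentation conforme des
surfaces de Riemann \`a bord et une caract\'erisation des courbes
s\'eparantes. Comment. Math. Helv. {\bf 81} (2006), 945--964.
\bibitem[GK]{GK} P.~G\'erard, T.~Kappeler: On the integrability of the
Benjamin--Ono equation on the torus. Comm. Pure Appl. Math. {\bf 74}
(2021), 1685--1747.
\bibitem[GPPS]{GPPS} A.~Girouard, L.~Parnovski, I.~Polterovich,
D.~Sher: The Steklov spectrum of surfaces: asymptotics and invariants.
Math. Proc. Cambridge Philos. Soc. {\bf 157} (2014), 379--389.
\bibitem[GP1]{GP1} A.~Girouard, I.~Polterovich: Upper bounds for
Steklov eigenvalues on surfaces. Electron. Res. Announc. Math. Sci.
{\bf 19} (2012), 77--85.
\bibitem[GP2]{GP2} A.~Girouard, I.~Polterovich: Spectral geometry of
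the Steklov problem. J. Spectr. Theory {\bf 7} (2017), 321--359.
\bibitem[HPS]{HPS} J.~Hersch, L.~E.~Payne, M.~M.~Schiffer: Some
inequalities for Stekloff eigenvalues. Arch. Rational Mech. Anal.
{\bf 57} (1975), 99--114.
\bibitem[Hi]{Hi} N.~Hitchin: Harmonic spinors. Adv. Math. {\bf 14}
(1974), 1--55.
\bibitem[HHN]{HHN} M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof,
N.~Nadirashvili: On the multiplicity of eigenvalues of the Laplacian on
surfaces. Ann. Global Anal. Geom. {\bf 17} (1999), 43--48.
\bibitem[Ja1]{Ja1} P.~Jammes: Prescription du spectre de Steklov dans
une classe conforme. Anal. PDE {\bf 7} (2014), 529--549.
\bibitem[Ja2]{Ja2} P.~Jammes: Multiplicit\'e du spectre de Steklov sur
les surfaces et nombre chromatique. Pacific J. Math. {\bf 282} (2016),
145--171.
\bibitem[KKP]{KKP} M.~Karpukhin, G.~Kokarev, I.~Polterovich:
Multiplicity bounds for Steklov eigenvalues on Riemannian surfaces.
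Ann. Inst. Fourier {\bf 64} (2014), 2481--2502.
\bibitem[Na]{Na} N.~Nadirashvili: Multiple eigenvalues of the Laplace
operator. Math. USSR--Sb. {\bf 61} (1988), 225--238.
\bibitem[Po]{Po} L.~S.~Pontryagin: Hermitian operators in spaces with
indefinite metric. Izv. Akad. Nauk SSSR Ser. Mat. {\bf 8} (1944),
243--280.
\bibitem[Sch]{Sch} M.~U.~Schmidt: Existence of minimizing Willmore
surfaces of prescribed conformal class. arXiv:math/0403301.
\bibitem[Se]{Se} B.~S\'evennec: Multiplicity of the second
Schr\"odinger eigenvalue on closed surfaces. Math. Ann. {\bf 324}
(2002), 195--211.
\end{thebibliography}
\end{document}
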